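# The constant problem for β-ensembles: complete large gap asymptotics for every β > 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\beta>0$ we prove complete asymptotic expansions, with explicit constant term, for the left tail of the Tracy–Widom $\beta$ law and for the large gap probabilities of the $\mathrm{Sine}_\beta$, Hua–Pickrell and hard edge processes. This proves the soft edge conjecture of Borot, Eynard, Majumdar and Nadal, and Forrester's conjecture for the general-$\beta$ Widom–Dyson constant. We also prove finite-$N$ formulas that hold uniformly from microscopic to macroscopic gaps. Finally, we find the exact asymptotics of the probability that a large interval contains a fixed number of points.

## 1. Introduction

Throughout, $\Delta$ is the Vandermonde determinant and
$$\tau=\frac\beta2,\qquad \nu=\tau-1,\qquad \chi=\frac{\tau+\tau^{-1}-3}{12},\qquad n_N=\tau N^2-\nu N .$$
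We use three $N$-point ensembles, one for each universal scaling limit.

**(S) Soft edge.** The density is proportional to $|\Delta(\lambda)|^\beta\prod e^{-\tau\lambda_j}$ on $(0,\infty)^N$. The largest of the points $(\lambda_j-4N)/(2^{4/3}N^{1/3})$ converge to the $\mathrm{Airy}_\beta$ process, whose top point has the law $TW_\beta$ [RRV, Theorem 1.4].

**(B) Bulk.** Let $\delta=\delta_1+i\delta_2$ with $\delta_1>-1/2$. The circular Jacobi density is proportional to $|\Delta(e^{i\theta})|^\beta\prod(2\sin\frac{\theta_j}2)^{2\delta_1}e^{\delta_2(\theta_j-\pi)}$ on $(0,2\pi)^N$. The smallest of the points $N\theta_j$ converge to the positive points of the Hua–Pickrell process $\mathrm{HP}_{\beta,\delta}$ [LV]. For $\delta=0$ this process is $\mathrm{Sine}_\beta$.

**(H) Hard edge.** Let $a>-1$. The density is proportional to $|\Delta(\lambda)|^\beta\prod\lambda_j^a$ on $(0,1)^N$. The smallest of the points $4N^2\lambda_j$ converge to the hard edge process [HM, LV]. This is also the limit of $4N\lambda_j$ for the weight $\lambda^ae^{-\tau\lambda}$ [RR].

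Let $E^S(k;t)$ be the probability that $\mathrm{Airy}_\beta$ has exactly $k$ points in $(-t,\infty)$. Thus $E^S(0;t)=\mathbb P(TW_\beta\le -t)$. Let $E^B(k;t)$ and $E^H(k;t)$ be the probabilities of exactly $k$ points in $(0,t)$ for the other two limits.

### Previous results

The study of these functions as $t\to\infty$ goes back to Dyson [D1]. Determining the multiplicative constant is known as the constant problem; see the survey [F2]. For $\beta=1,2,4$ it was solved in the bulk in [K, E, DIKZ] and at the soft edge in [DIK, BBD]. At the hard edge with $\beta=2$ it was solved in [DKV]. These proofs rely on determinantal or Pfaffian structure.

For general $\beta$, the best results I know of are the following.

* **Soft edge.** Only the leading term $\log E^S(0;t)\sim-\beta t^3/24$ is known [RRV]. Borot, Eynard, Majumdar and Nadal [BEMN] conjectured the full expansion, including the constant. Finite ensembles are treated in [BG], which gives expansions for a fixed macroscopic gap, and in [WZ], on lower tail large deviations.
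* **Bulk.** Valkó and Virág [VV] found the asymptotics for $\mathrm{Sine}_\beta$ up to an undetermined constant, whose value was conjectured by Forrester [F2]. Li and Valkó [LV] state the analogue for $\mathrm{HP}_{\beta,\delta}$ without proof, again with an undetermined constant.
* **Hard edge.** Ramírez, Rider and Zeitouni [RRZ] found the asymptotics up to an undetermined constant. Forrester [F3] found the constant for integer $a$ and predicted a double gamma expression in general.
* **$k\ge1$ points in the gap.** The exponential and power factors were conjectured in [D2, FS] for the bulk and in [FW] for the edges.

### Results

Let $A(z)$ be the logarithm of the Barnes double gamma function, defined by analytic continuation in $w$:
$$A(z)=\frac{\partial}{\partial w}\Big|_{w=0}\ \sum_{i,j\ge0}(z+i+j\tau)^{-w},\qquad \Re z>0 .$$
Put $\gamma=3\chi+(\delta_1^2-\delta_2^2-\nu\delta_1)/\tau$ and
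$$\begin{aligned}
K^S&=A(1)-(\chi+\nu^2/\tau)\log2,\\
K^B&=K^S+2\Re A(1+\delta)-\frac{\delta_1}{\tau}\big(2(\delta_1-\nu)\log2+\pi\delta_2\big),\\
K^H&=A(1)-A(1+a)+\frac{a(a-3\nu)}{\beta}\log 2 .
\end{aligned}$$

**Theorem 1.** *Let $\beta>0$. Put $s=\sqrt2\,t^{3/2}$, $s=t/4$ and $s=2\sqrt t$ in cases (S), (B) and (H) respectively. In each case there are real numbers $c_j$ such that, for every $J\ge1$, as $t\to\infty$,*
$$\begin{aligned}
\log E^S(0;t)&=-\frac{\beta t^3}{24}+\frac{\sqrt2\,\nu}{3}t^{3/2}+\chi\log(\tau s)+K^S+\mathcal E,\\
\log E^B(0;t)&=-\frac{\beta t^2}{64}+\Big(\frac\nu4+\frac{\delta_2}2\Big)t+\gamma\log(\tau s)+K^B+\mathcal E,\\
\log E^H(0;t)&=-\frac{\beta t}{8}+a\sqrt t+\frac{a(\nu-a)}{\beta}\log(\tau s)+K^H+\mathcal E,
\end{aligned}$$
*where $\mathcal E=\sum_{1\le j<J}c_js^{-j}+O(s^{-J})$. Each $c_j$ is given by a finite recursion.*

*In case (S), and in case (B) with $\delta=0$, $\tau^{j/2}c_j$ is a polynomial in $\tau^{1/2}-\tau^{-1/2}$ with rational coefficients and with the parity of $j$. Hence the series $\sum c_js^{-j}$ is invariant under $(\beta,s)\mapsto(4/\beta,-\beta s/2)$.*

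In particular, the constant multiplying $t^{3\chi/2}$ in the Tracy–Widom tail and the constant multiplying $(t/2)^{3\chi}$ for $\mathrm{Sine}_\beta$ are
$$2^{\frac{17}8-\frac{25}{24}(\tau+1/\tau)}\,\tau^\chi e^{A(1)}\qquad\text{and}\qquad 2^{3-\frac43(\tau+1/\tau)}\big(\tau^\chi e^{A(1)}\big)^3 .$$
These are the values conjectured in [BEMN] and [F2]. In the notation of [F2], $\tau^\chi e^{A(1)}=\sqrt{2\pi}/\rho_2(1,2/\beta)$. For $\beta=2$ we have $A(1)=\zeta'(-1)$, and the classical constants follow. The exponent $\gamma$ is the one stated in [LV], after correcting the sign of the term $2/\beta$ in the arXiv version.

Theorem 1 comes from the analysis of finite ensembles. Let $P_N$ be the probability that the $N$-point ensemble has no point in the following gap.

| case | gap | parameters | $s$ |
|---|---|---|---|
| (S) | $(4Ng,\infty)$ | $0<g<1,\ \mu=\sqrt{1-g^2}$ | $N\mu^3$ |
| (B) | $(0,2\alpha)$ | $0<\alpha<\pi,\ \mu=\sin\frac\alpha2,\ c=\cos\frac\alpha2$ | $N\mu$ |
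| (H) | $(0,u^2)$ | $0<u<1$ | $4Nu/(1+u)^2$ |

**Theorem 2.** *Uniformly over all $N$ and all gaps with $s\ge1$, $\log P_N$ equals $O(1/s)$ plus*
$$\begin{aligned}
\text{(S)}\quad&\tau N^2\big(\log g-2g+\tfrac{g^2}2+\tfrac32\big)+\nu N(\operatorname{artanh}\mu-\mu)+\chi\log(\tau s)+K^S,\\
\text{(B)}\quad&(n_N+2\delta_1N)\log c+\Big(N+\frac{\delta_1}\tau\Big)\big(\nu\log(1+\mu)+\delta_2\alpha\big)+\gamma\log(\tau s)+K^B,\\
\text{(H)}\quad&n_N\log(1-u^2)+2aN\log(1+u)+\frac{a(\nu-a)}\beta\log(\tau s)+K^H .
\end{aligned}$$

**Theorem 3.** *Fix $k\ge1$, take $\delta=0$ in case (B), and put $G_k=\prod_{j=1}^k\big(\Gamma(j\tau)/\sqrt{2\pi}\big)$. With $s$ as in Theorem 1, as $t\to\infty$,*
$$\frac{E^S(k;t)}{E^S(0;t)}\sim G_k\frac{e^{\beta ks/3}}{(4\beta s)^{k(\tau k+\nu)/2}},\qquad
\frac{E^B(k;t)}{E^B(0;t)}\sim G_k\frac{e^{\beta ks}}{(4\beta s)^{k(\tau k+\nu)/2}},$$
$$\frac{E^H(k;t)}{E^H(0;t)}\sim G_k\,\frac{e^{\beta ks/2}}{(\beta s)^{k(a+\tau k)}}\prod_{j=0}^{k-1}\frac{\Gamma(1+a+j\tau)}{\sqrt{2\pi}} .$$

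This proves the conjectures of [D2, FS, FW] for fixed $k$ and supplies the constants. We do not treat $k$ growing with $t$. (In the soft edge formula quoted in [F2], the coefficient $2\sqrt2/3$ should be $\sqrt2/3$, as the case $k=0$ shows.)

### Method

As in [DIKZ, DIK], we integrate the logarithmic derivative of $P_N$ from the degenerate limit in which the allowed region shrinks to a point, where $P_N$ reduces to a Selberg integral. This needs estimates that are uniform down to microscopic gaps, which those papers obtain by Riemann–Hilbert analysis.

We use loop equations instead [J, BG]. The idea of extracting high moment bounds from them comes from [BMP]. Two further ideas give the uniformity.

1. A Möbius map sends to infinity the point of the gap where an extra particle would settle. All three problems then have one normal form, in which the loop equations are triangular in the power sums.
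2. The first two loop equations have a spurious solution at the soft edge. We exclude it with a vector field whose pole is placed at a configuration-dependent point.

The outside inputs are the three scaling limits above, the Selberg integral and its classical variants, and, for Theorem 3, Prékopa's theorem.

## 2. A normal form

For $0\le g<1$ and $0<\mu\le1$ define
$$r=1-g^2,\qquad I=[g-1,g+1],\qquad s=Nr\mu,$$
$$h(x)=r+2gx-x^2,\qquad \omega(x)=x^2+\mu^2h(x),\qquad \hat\omega(x)=\frac{\omega(x)-\omega(0)}x,\qquad \sigma=h\omega .$$
On $I$ we have $h\ge0$ and $\omega>0$, and $h$ vanishes at both endpoints.

We show that each ensemble, conditioned on an empty gap, transforms into a law on $I^N$ with density proportional to $|\Delta(x)|^\beta\prod w(x_j)$, where
$$\sigma\,w'/w=-\beta N\,h\hat\omega+\nu\,h\omega'+b \tag{1}$$
and $b=\sum_{i\le3} b_ix^i$ is a polynomial that does not depend on $N$. In cases (S) and (B) we also insert a fixed charge $\eta\ge0$ in the gap. It is needed only for Theorem 3, and $P_N=P_N^0$.

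A Möbius substitution with denominator $d(x)$ multiplies the weight by a constant times $|d(x)|^{-\beta(N-1)-2}=|d(x)|^{-\beta N+2\nu}$. Below, $Z_N$ is the normalizing constant of the ensemble in question.

**(S)** Substitute $\lambda=2Ng(1+y)$ and set
$$P_N^\eta=Z_N^{-1}(2Ng)^{n_N}e^{-\beta N^2g}\int_{[-1,1]^N}|\Delta(y)|^\beta\prod_j e^{-\beta Ngy_j}(1-gy_j)^\eta\,dy. \tag{2}$$
Here $\mu^2=r$, so $\omega=(r+gx)^2$. The map $y=x/(r+gx)$ sends $I$ onto $[-1,1]$, and $1-gy=r/(r+gx)$. Thus (1) holds with
$$w=(r+gx)^{-\beta N+2\nu-\eta}\,e^{-\beta Ngx/(r+gx)},\qquad b=-\eta g(r+gx)h .$$

**(B)** Take $g=0$, so that $\omega=\mu^2+c^2x^2=1-c^2h$. Put $\varepsilon=\mu/c$, $\theta=\pi+\alpha+2\varphi$ and $x=\varepsilon\tan\varphi$. The arc $(2\alpha,2\pi)$ corresponds to $(-1,1)$, and
$$|e^{i\theta}-e^{i\theta'}|=\tfrac2\varepsilon\cos\varphi\cos\varphi'\,|x-x'|,\qquad 2\sin\tfrac\theta2=2c(1-x)\cos\varphi,\qquad |e^{i\theta}-e^{i\alpha}|=2\cos\varphi .$$
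Inserting $\prod|e^{i\theta_j}-e^{i\alpha}|^\eta$ in the integral for $P_N$ gives
$$P_N^\eta=Z_N^{-1}(2/\varepsilon)^{n_N}(2c)^{2\delta_1N}e^{\delta_2\alpha N}2^{\eta N}\int_{I^N}|\Delta(x)|^\beta\prod_j w(x_j)\,dx, \tag{3}$$
where
$$w=(1-x)^{2\delta_1}w_1,\qquad w_1=(1+x^2/\varepsilon^2)^{-(\beta N-2\nu+2\delta_1+\eta)/2}\,e^{2\delta_2\arctan(x/\varepsilon)} .$$
Thus (1) holds with $b=-2\delta_1(\omega+x)+2\delta_2\mu c\,h-\eta x(1-\omega)$.

**(H)** Take $\mu=1$ and $g=(1-u)/(1+u)$, so that $\omega=r+2gx$. The map $\lambda=(1-g)^2/\omega(x)$ sends $I$ onto $[u^2,1]$. Thus (1) holds with
$$w=\omega^{-\beta N+2\nu-a},\qquad b=2g(\nu-a)h .$$

In each case $s=Nr\mu$ agrees with the table. The parameter vector
$$\mathbf p=\Big(g,\ \mu,\ \frac1{1+\mu},\ \frac{b_0}{r\mu},\ b_1,\ b_2,\ b_3\Big)$$
extends to a continuous function of $\mu\in[0,1]$ in cases (S) and (B), and of $u\in[0,1]$ in case (H).

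From now on $\mathbb E$ refers to the law on $I^N$, and **we assume $s\ge1$. Constants may depend on $\beta,\delta,a,\eta$ and on fixed indices, but never on $N$ or on the size of the gap.**

## 3. Loop equations

Let $v$ be smooth and vanish at the endpoints of $I$. Put $\partial_v=\sum_jv(x_j)\partial_{x_j}$ and
$$\mathcal D[v]=\sum_{i,j}\frac{v(x_i)-v(x_j)}{x_i-x_j},\qquad L[v]=\tau\mathcal D[v]-\nu\sum_jv'(x_j)+\sum_j\frac{vw'}{w}(x_j),$$
where the diagonal terms of $\mathcal D$ are $v'(x_j)$. For symmetric $F\in C^1(I^N)$,
$$\mathbb E\big[F\,L[v]\big]=-\mathbb E[\partial_vF]. \tag{4}$$
This is the divergence theorem on $\{x_1<\dots<x_N\}$. There are no boundary terms, because the density vanishes on the diagonals and $vw\to0$ at the endpoints.

Let $p_m=\sum_jx_j^m$ and $W(z)=\sum_{m\ge0}p_mz^{-m-1}$. We work with Laurent series at infinity, and $[z^{-1}]$ denotes the coefficient of $z^{-1}$. Define
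$$R(z)=\sqrt{-h(z)}=z-g-\frac1{2z}-\cdots,\qquad \rho(z)=\sum_{m\ge0}\rho_mz^{-m-1}=\frac1{r\mu z}+\frac1{zR\,(z+\mu R)} .$$
Then
$$\rho_0=\frac Ns,\qquad\rho_1=0,\qquad\rho_2=\frac1{1+\mu},\qquad\rho_3=\frac{g(1+2\mu)}{(1+\mu)^2},$$
and each $\rho_m$ with $m\ge1$ is a polynomial in $\mathbf p$. Since $\omega=(z-\mu R)(z+\mu R)$ and $\omega(0)=r\mu^2$,
$$s\,\omega\rho=N\hat\omega+s/R. \tag{5}$$

Put $X_m=p_m-s\rho_m$, so that $X_0=0$ and $X_1=p_1$. For a polynomial $f=\sum f_mx^m$ write
$$\sum_jf(x_j)=s\langle f\rangle+X[f],\qquad \langle f\rangle=\sum f_m\rho_m,\qquad X[f]=\sum f_mX_m .$$
By (5),
$$\langle\omega f\rangle=[z^{-1}]\frac fR=\frac1\pi\int_0^\pi f(g+\cos\theta)\,d\theta. \tag{6}$$

Take $v=x^m\sigma$ with $m\ge0$, and write $L_m$ and $\partial_m$ for $L[v]$ and $\partial_v$. Since $\mathcal D[v]=[z^{-1}]\,vW^2$, equation (1) gives
$$L_m=\tau Q_m+\sum_j\phi_m(x_j),$$
where
$$Q_m=[z^{-1}]\,z^mh\,(\omega W^2-2N\hat\omega W),\qquad \phi_m=x^mb-\nu(x^mh)'\omega .$$

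**Lemma 4.** *We have $Q_m=-2s\widetilde X_{m+1}+B_m$. Here*

* *$\widetilde X_{m+1}$ is $X_{m+1}$ plus a linear form in $X_1,\dots,X_m$, with $\widetilde X_1=X_1$ and $\widetilde X_2=X_2-gX_1$;*
* *$B_m$ is a linear combination of the $X_iX_j$ with $i+j\le m+3$.*

*All coefficients are polynomials in $\mathbf p$.*

*Proof.* Write $W=s\rho+\mathcal X$ with $\mathcal X=\sum_{l\ge1}X_lz^{-l-1}$. By (5) and $R^2=-h$,
$$h(\omega W^2-2N\hat\omega W)=-N^2\,\frac{r^2\mu^2+h\hat\omega^2}{\omega}-2sR\mathcal X+\sigma\mathcal X^2 .$$
The first term is a polynomial, because
$$z^2(r^2\mu^2+h\hat\omega^2)=\omega\cdot\big(r^2\mu^2+h(\omega-2r\mu^2)\big)$$
and $\omega(0)\ne0$. So we may take $\widetilde X_{m+1}=[z^{-1}]z^mR\mathcal X$ and $B_m=[z^{-1}]z^m\sigma\mathcal X^2$. ∎

We need $Q_0$ and $Q_1$ explicitly. The top coefficients of $\sigma$ are
$$\sigma_2=r+4g^2\mu^2-2r\mu^2,\qquad \sigma_3=2g(1-2\mu^2),\qquad \sigma_4=-(1-\mu^2).$$
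Put
$$M=\sum_j\omega(x_j)=s\mu+2g\mu^2p_1+(1-\mu^2)p_2\ \ge0 .$$
Expanding the definition of $Q_m$ gives
$$Q_0=-2p_1(M-gp_1), \tag{7}$$
$$Q_1=s^2-2s\mu p_2-(1-\mu^2)p_2^2+p_1\big(4gs\mu+\sigma_2p_1+2\sigma_3p_2+2\sigma_4p_3\big). \tag{8}$$

In case (S) we also use (4) in the variables $y_j$ of (2). For $z>1$ put
$$v_z(y)=\frac{1-y^2}{z-y}=\frac{1-z^2}{z-y}+z+y,\qquad Y(z)=\sum_j\frac1{z-y_j}-Ng .$$
Then $\mathcal D[v_z]=(1-z^2)(Y+Ng)^2+N^2$, and so
$$H(z):=\mathcal D[v_z]-2Ng\sum_jv_z(y_j)=(1-z^2)Y(z)^2+N^2(gz-1)^2-N^2g^2-2Ng\sum_jy_j. \tag{9}$$
The point $z_0=1/g$ corresponds to $x=\infty$. We have
$$\frac1{z_0-y}=\frac{g(r+gx)}r,\qquad z_0^2-1=\frac r{g^2},\qquad Y(z_0)=\frac{g^2p_1}{r}. \tag{10}$$

## 4. Uniform concentration

**Proposition 5.** *For all $m,q\ge1$ we have $\|X_m\|_{L^q}\le C_{m,q}$. Moreover $\|X_1\|_{L^q}\le C\sqrt q$ with $C$ independent of $q$.*

*Proof.* **Step 1: the $Q_m$ are small.** Let $\Lambda=(s^2+p_1^2+p_2^2)^{1/2}\ge1$. Since $|x_j|\le2$, we have $|p_l|\le2^{l-2}p_2$ for $l\ge2$. Hence every $X_l$ is $O(\Lambda)$.

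By (6), the numbers $\langle\phi_m\rangle$ and $\langle x^l\sigma\rangle$ are polynomials in $\mathbf p$, so they are bounded. Therefore $\sum_j\phi_m(x_j)=O(\Lambda)$ and
$$\partial_mX_l=l\,s\langle x^{m+l-1}\sigma\rangle+l\,X[x^{m+l-1}\sigma]=O(\Lambda). \tag{11}$$
By Lemma 4, $L_m$ and $\partial_mL_m$ are $O(\Lambda^2)$, and $\partial_m\Lambda=O(\Lambda)$. So $T=L_m/\Lambda$ satisfies $T=O(\Lambda)$ and $\partial_mT=O(\Lambda)$.

For an integer $q\ge1$, apply (4) with $F=T^{2q-1}/\Lambda$. This gives $\mathbb E\,T^{2q}\le C_m\,q\,\mathbb E\,T^{2q-2}$. It follows that
$$\|Q_m/\Lambda\|_{L^q}\le C_m\sqrt q. \tag{12}$$
Put $\Xi=(|Q_0|+|Q_1|)/\Lambda$.

**Step 2: a deterministic bound.** We claim that
$$|p_1|\le C\,\Xi\qquad\text{whenever } gp_1\le0\ \text{ or }\ \mu^2\ge\tfrac34. \tag{13}$$
Let $D=s\mu+(1-\mu^2)p_2+g|p_1|$. From $\sum_jh(x_j)\ge0$ we get $\mu^2p_2\le s\mu+2g|p_1|$, so $p_2\le2D$. By Cauchy–Schwarz, $r\mu^2p_1^2\le r\mu^2Np_2=s\mu p_2\le D\Lambda$. Hence $\sigma_2p_1^2=p_1^2+O(D\Lambda)$.

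Every term of (8) other than $s^2$ and $\sigma_2p_1^2$ is $O(D\Lambda)$. So $\Lambda^2=Q_1+O(D\Lambda)$, and therefore
$$\Lambda\le\Xi+CD .$$

If $gp_1\le0$, then $M\ge0$ gives $D\le M+3g|p_1|\le3(M-gp_1)$. If $gp_1>0$ and $\mu^2\ge3/4$, then
$$M-gp_1=s\mu+(1-\mu^2)p_2+(2\mu^2-1)gp_1\ge D/2 .$$
In both cases (7) gives $|p_1|D\le\frac32\Xi\Lambda$. Therefore
$$|p_1|\Lambda\le|p_1|\Xi+C|p_1|D\le C'\,\Xi\Lambda,$$
which proves (13).

By (12) and (13), the bound on $X_1=p_1$ holds in cases (B) and (H), and in case (S) when $g\le1/2$. In case (S) with $g>1/2$, only the positive part of $p_1$ remains.

**Step 3: a random pole.** Assume case (S) with $g>1/2$, and work in the variables $y_j$. Put $d=z_0-1\in(0,1)$ and $Y_0=Y(z_0)$.

The function $Y$ decreases strictly on $(1,\infty)$ to the limit $-Ng$. So on $\{Y_0\ge0\}$ it has a unique zero $z_*\ge z_0$. By the implicit function theorem, $z_*$ is a smooth symmetric function of the configuration near this set. Its derivatives
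$$\partial_{y_j}z_*=\frac{(z_*-y_j)^{-2}}{\sum_i(z_*-y_i)^{-2}}$$
are nonnegative and sum to $1$. On $\{Y_0\ge0\}$ let
$$v=v_{z_0}-v_{z_*}=(1-y^2)\kappa(y),\qquad \kappa(y)=\frac{z_*-z_0}{(z_0-y)(z_*-y)}\ge0 .$$
Note that $\sum_j\kappa(y_j)=Y_0$.

Let $F=(Y_0)_+^q$ with $q\ge2$. Apply the divergence theorem to the $C^1$ vector field $(Fv(y_j))_j$. We get (4) with one extra term, because $v$ depends on $z_*$:
$$0=\mathbb E\Big[F\Big(\tau H(z_0)-\tau H(z_*)-\nu\sum_jv'(y_j)-\eta\sum_j\frac{v(y_j)}{z_0-y_j}+\sum_j\frac{1-y_j^2}{(z_*-y_j)^2}\,\partial_{y_j}z_*\Big)+\partial_vF\Big].$$
We estimate the terms on $\{Y_0\ge0\}$, using $1-y^2\le2(z_0-y)$ and $z_*-y\ge z_0-y\ge d$.

* By (9), $H(z_0)-H(z_*)=-(z_0^2-1)Y_0^2-N^2(gz_*-1)^2\le-2dY_0^2$.
* Since $|\kappa'|\le2\kappa/(z_0-y)$, we have $|v'|\le6\kappa$. Hence $|\sum_jv'(y_j)|\le6Y_0$.
* The term with $\eta$ is nonpositive, and the last sum is at most $2/d$.
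* We have $\partial_vY_0=\sum_jv(y_j)(z_0-y_j)^{-2}\le2Y_0/d$, so $\partial_vF\le2qF/d$.

Thus the bounded variable $U=d\,(Y_0)_+$ satisfies
$$\beta\,\mathbb E\,U^{q+2}\le6|\nu|\,\mathbb E\,U^{q+1}+2(q+1)\,\mathbb E\,U^q .$$
By Hölder's inequality, $\beta\|U\|_{q+2}^2\le6|\nu|\,\|U\|_{q+2}+2(q+1)$. So $\|U\|_q\le C\sqrt q$. By (10), $(p_1)_+=(z_0+1)U\le3U$. This completes the bound on $X_1$.

**Step 4: higher power sums.** Equation (8) factors as
$$Q_1=-X_2\,D'+O(|p_1|\Lambda),\qquad D'=(1-\mu^2)p_2+(1+\mu)s\ge1 .$$
Also $\Lambda\le s+|p_1|+2D\le CD'(1+|p_1|)$. Hence
$$|X_2|\le C(\Xi+|p_1|)(1+|p_1|).$$
So $X_2$ and $\Lambda/s$ are bounded in every $L^q$.

If $m\ge2$ and $i+j\le m+3$, then $\min(i,j)\le m$. Lemma 4 therefore gives
$$|X_{m+1}|\le C_m\frac\Lambda s\Big(\frac{|Q_m|}\Lambda+|X_1|+\dots+|X_m|\Big).$$
Induction on $m$, with (12) and Hölder's inequality, finishes the proof. ∎

## 5. Expansion of all moments

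**Proposition 6.** *For every polynomial $F$ in $X_1,X_2,\dots$ there are polynomials $F^{[j]}(\mathbf p)$ such that, for every $J\ge0$,*
$$\mathbb E F=\sum_{0\le j<J}F^{[j]}(\mathbf p)\,s^{-j}+O(s^{-J}).$$
*Up to errors $O(1/s)$,*
$$\beta\,\mathbb EX_1=\langle b\rangle,\qquad \beta\,\mathbb EX_2=g\langle b\rangle+\langle xb\rangle+\frac\nu2,\qquad \tau\,\mathbb EX_1^2=\frac14+\frac{\langle b\rangle^2}{2\beta}. \tag{14}$$

*Proof.* Write $F_l=\partial F/\partial X_l$. Dividing (4) by $s$ and using Lemma 4 and (11) gives
$$\begin{aligned}
\beta\,\mathbb E[\widetilde X_{m+1}F]={}&\langle\phi_m\rangle\,\mathbb EF+\sum_l l\,\langle x^{m+l-1}\sigma\rangle\,\mathbb EF_l\\
&+\frac1s\,\mathbb E\Big[(\tau B_m+X[\phi_m])F+\sum_l l\,X[x^{m+l-1}\sigma]\,F_l\Big].
\end{aligned} \tag{15}$$
Give $X_l$ weight $l$. Write a nonconstant monomial as $X_{m+1}F$, with $m$ maximal. Then (15) expresses its expectation through expectations of monomials of smaller weight, plus $1/s$ times the expectation of a polynomial. All coefficients are polynomials in $\mathbf p$.

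The case $J=0$ is Proposition 5. If the claim holds for $J$ and all polynomials, then it holds for $J+1$ by induction on the weight. This also defines the $F^{[j]}$ recursively.

For (14), take $(m,F)=(0,1)$, $(1,1)$ and $(0,X_1)$. By (6), $\langle h'\omega\rangle=0$, $\langle(xh)'\omega\rangle=-1/2$ and $\langle\sigma\rangle=1/2$. ∎

The next lemma integrates the error terms.

**Lemma 7.** *Let $\psi(u)$ be one of $u^3$, $u$ and $4u/(1+u)^2$, and let $\vartheta$ be its order of vanishing at $0$. Put $s=N\psi(u)$. Suppose that, for every $J\ge1$ and uniformly for $s\ge1$,*
$$\sqrt{1-u^2}\ \mathcal R_N(u)=\sum_{1\le j<J}f_j(u)s^{-j}+O(s^{-J}),\qquad f_j\in C[0,1].$$
*Then $\mathcal T_N(u)=-\int_u^1\mathcal R_N(v)\,dv/v$ is $O(1/s)$ and tends to $0$ as $u\to1$. If $N\to\infty$ with $s$ fixed, every limit point of $\mathcal T_N$ equals*
$$-\sum_{1\le j<J}\frac{f_j(0)}{\vartheta j}\,s^{-j}+O(s^{-J}).$$

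*Proof.* The function $\psi$ is increasing, so the hypothesis applies on $[u,1)$. For $f\in C[0,1]$ and $j\ge1$, the expression
$$\psi(u)^j\int_u^1\frac{f(v)\,dv}{\psi(v)^j\,v\sqrt{1-v^2}}$$
is bounded on $(0,1)$. By l'Hôpital's rule it tends to $f(0)/(\vartheta j)$ as $u\to0$. Apply this to each term and to the error bound. ∎

Below, $\mathcal R_N$ denotes any function satisfying this hypothesis, in the variable $\mu$ in cases (S) and (B), and in the variable $u$ in case (H).

## 6. Proof of Theorems 1 and 2

### 6.1 Normalizing constants

Put
$$\Pi_N(a)=\prod_{j=0}^{N-1}\Gamma(1+a+j\tau),\qquad \Pi^*_N(a)=\prod_{j=N}^{2N-1}\Gamma(1+a-\nu+j\tau),\qquad \Upsilon_N=\prod_{j=1}^N\frac{\Gamma(1+j\tau)}{\Gamma(1+\tau)} .$$
The Selberg, Laguerre and Morris integrals [F1, Chapter 4] give
$$Z_N^H(a)=\Upsilon_N\frac{\Pi_N(a)\Pi_N(0)}{\Pi_N^*(a)},\qquad Z_N^S=\tau^{-n_N}\Upsilon_N\Pi_N(0),\qquad Z_N^B=(2\pi)^N\Upsilon_N\frac{\Pi_N(2\delta_1)}{|\Pi_N(\delta)|^2}. \tag{16}$$

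We use two classical properties of $A$. The first is Lerch's formula,
$$A(z)-A(z+\tau)=\log\Gamma(z)-\tfrac12\log2\pi .$$
The second is the Stirling expansion. With $\chi_a=\chi+a(a-\nu)/\beta$, for fixed $a\in\mathbb C$ and $x\to+\infty$,
$$-A(1+a+x)=\frac{x^2}{2\tau}\Big(\log x-\frac32\Big)+\frac{a-\nu/2}{\tau}\,x(\log x-1)+\chi_a\log x+O(1/x).$$
It follows from the Mellin representation of the double zeta function and the expansion
$$\frac{e^{-(1+a)y}}{(1-e^{-y})(1-e^{-\tau y})}=\frac1{\tau y^2}-\frac{a-\nu/2}{\tau y}+\chi_a+O(y).$$
With $\ell=\log(\tau N)$ we obtain, up to $O(1/N)$,
$$\begin{aligned}
\log\Pi_N(a)&=\tfrac N2\log2\pi+\tfrac{\tau N^2}2\big(\ell-\tfrac32\big)+\big(a-\tfrac\nu2\big)N(\ell-1)+\chi_a\ell+A(1+a),\\
\log\Pi^*_N(a)&=\tfrac N2\log2\pi+\tfrac{3\tau N^2}2\big(\ell-\tfrac32\big)+\big(a-\tfrac{3\nu}2\big)N(\ell-1)+\big(2\tau N^2+(2a-3\nu)N+\chi_{a-\nu}\big)\log2 .
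\end{aligned} \tag{17}$$

### 6.2 Soft edge

Differentiate (2) and use $gy/(1-gy)=gx/r$:
$$g\,\partial_g\log P_N^\eta=n_N-\beta N^2g-\beta Ng\,\mathbb E\sum_jy_j-\frac{\eta g}r\,\mathbb EX_1 .$$
We eliminate $\mathbb E\sum y_j$ with the identity $\mathbb E\,L[v_{z_0}]=0$ in the $y$ variables. Use (9), (10) and
$$\sum_jv_{z_0}'(y_j)=N-\frac Mr,\qquad \frac{v_{z_0}(y)}{z_0-y}=\frac{g^2h(x)}r .$$
The result is
$$g\,\partial_g\log P_N^\eta=\tau N^2(1-g)^2+\frac1r\,\mathbb E\Big[\tau g^2X_1^2-\nu M+\eta g^2\sum_jh(x_j)-\eta gX_1\Big].$$
Now $M=s+2grX_1+g^2X_2$ and $\sum_jh(x_j)=Nr/(1+\mu)+2gX_1-X_2$. Also $\mu\partial_\mu=-(r/g^2)\,g\partial_g$. Hence
$$\begin{aligned}
\mu\,\partial_\mu\log P_N^\eta={}&-\frac{\tau N^2r(1-g)^2}{g^2}+\frac{\nu s}{g^2}-\frac{\eta Nr}{1+\mu}\\
&+\mathbb E\Big[(\nu+\eta)X_2-\tau X_1^2+\frac{2\nu r+\eta(2r-1)}{g}X_1\Big].
\end{aligned} \tag{18}$$

The values of $\rho_0,\dots,\rho_3$ give $\langle(r+gx)h\rangle=1/(1+\mu)$. Together with $\langle(r+gx)^2h\rangle=1/2$, this yields
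$$\langle b\rangle=-\frac{\eta g}{1+\mu},\qquad \langle xb\rangle=-\eta\Big(\frac12-\frac r{1+\mu}\Big).$$
Note that $\nu^2/(2\beta)-1/4=3\chi$. By Proposition 6, the expectation in (18) equals
$$3\chi-\frac{\eta(\eta+\nu)}{\beta(1+\mu)}+\mathcal R_N. \tag{19}$$

Take $\eta=0$ and integrate. For a constant $C_N$ independent of $g$,
$$\log P_N=\tau N^2\big(\log g-2g+\tfrac{g^2}2+\tfrac32\big)+\nu N(\operatorname{artanh}\mu-\mu)+3\chi\log\mu+C_N+\mathcal T_N .$$
Let $g\to0$ with $N$ fixed. Then $\operatorname{artanh}\mu=\log(2/g)+o(1)$. By (2) and (16), $P_N\sim(4\tau Ng)^{n_N}\Pi_N(0)/\Pi_N^*(0)$. Therefore, by (17),
$$\begin{aligned}
C_N&=n_N\log(4\tau N)+\log\frac{\Pi_N(0)}{\Pi_N^*(0)}-\tfrac32\tau N^2+\nu N(1-\log2)\\
&=\chi\ell+A(1)-\chi_{-\nu}\log2+O(1/N)\\
&=\chi\ell+K^S+O(1/N).
\end{aligned}$$

### 6.3 Bulk

Let $\mathcal J$ be the integral in (3). Since $w_1$ is a function of $x/\varepsilon$,
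$$\varepsilon\,\partial_\varepsilon\log\mathcal J=-\mathbb E\sum_jx_j\frac{w_1'}{w_1}(x_j).$$
Split $x=x\omega+v$ with $v=c^2(x-x^3)$. For the first part use
$$\omega w_1'/w_1=-(\beta N-2\nu+2\delta_1+\eta)c^2x+2\delta_2\mu c .$$
For the second part use $\mathbb E\,L[v]=0$, where
$$L[v]=c^2\big[\tau(N^2-2Np_2-p_1^2)-\nu(N-3p_2)-2\delta_1(p_1+p_2)\big]+\sum_j\frac{vw_1'}{w_1}(x_j).$$
This gives
$$\varepsilon\,\partial_\varepsilon\log\mathcal J=c^2\,\mathbb E\big[n_N+(\nu+\eta)p_2-\tau p_1^2-2\delta_1p_1\big]-2\delta_2\mu c\,\mathbb Ep_1 .$$
Since $\mu\partial_\mu=c^{-2}\varepsilon\partial_\varepsilon$, (3) yields
$$\begin{aligned}
\mu\,\partial_\mu\log P_N^\eta={}&-(n_N+2\delta_1N)\frac{\mu^2}{c^2}+\frac{2\delta_2N\mu}c+\frac{(\nu+\eta)N\mu}{1+\mu}\\
&+\mathbb E\Big[(\nu+\eta)X_2-\tau X_1^2-2\Big(\delta_1+\frac{\delta_2\mu}c\Big)X_1\Big].
\end{aligned} \tag{20}$$
Here $\langle h\rangle=1/(\mu(1+\mu))$ and $\rho_m=0$ for odd $m$. Using (6),
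$$\langle b\rangle=-2\delta_1+\frac{2\delta_2c}{1+\mu},\qquad \langle xb\rangle=-\frac{2\delta_1}{1+\mu}-\eta\Big(\frac1{1+\mu}-\frac12\Big). \tag{21}$$

Take $\eta=0$. By Proposition 6, the expectation in (20) equals
$$\gamma+\frac{\delta_1}\tau\Big(\frac{\nu\mu}{1+\mu}+\frac{2\delta_2\mu}c\Big)+\mathcal R_N .$$
Integrating,
$$\log P_N=(n_N+2\delta_1N)\log c+\Big(N+\frac{\delta_1}\tau\Big)\big(\nu\log(1+\mu)+\delta_2\alpha\big)+\gamma\log\mu+C_N+\mathcal T_N .$$
As $\alpha\to\pi$ we have $w_1\to1$ uniformly, so $P_N\sim(4c)^{n_N+2\delta_1N}e^{\pi\delta_2N}Z_N^H(2\delta_1)/Z_N^B$. By (16), (17) and $\gamma=\chi+2\Re\chi_\delta$,
$$\log\frac{Z_N^H(2\delta_1)}{Z_N^B}=-\big(2n_N+4\delta_1N-\nu N+\chi_{2\delta_1-\nu}\big)\log2+\gamma\ell+A(1)+2\Re A(1+\delta)+O(1/N).$$
Since $\chi_{2\delta_1-\nu}=\chi+\nu^2/\tau+\delta_1(2\delta_1-3\nu)/\tau$, we get $C_N=\gamma\ell+K^B+O(1/N)$.

### 6.4 Hard edge

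Substituting $\lambda=1-(1-u^2)y$ gives
$$P_N=\frac{(1-u^2)^{n_N}}{Z_N^H(a)}\int_{[0,1]^N}|\Delta(y)|^\beta\prod_j\big(1-(1-u^2)y_j\big)^a\,dy .$$
From $\lambda=(1-g)^2/(r+2gx)$ we have
$$\sum_j\frac1{\lambda_j}=\frac Nu+\frac{1-u^2}{2u^2}X_1. \tag{22}$$
Therefore
$$u\,\partial_u\log P_N=\frac{2u^2}{1-u^2}\Big(-n_N+a\,\mathbb E\sum_j(\lambda_j^{-1}-1)\Big)=-\frac{2u^2n_N}{1-u^2}+\frac{2aNu}{1+u}+a\,\mathbb EX_1 .$$
Here $\langle h\rangle=1/2$, so $\mathbb EX_1=(\nu-a)g/\beta+\mathcal R_N$. Also $g=u\,\partial_u\log r$. Thus
$$\log P_N=n_N\log(1-u^2)+2aN\log(1+u)+\frac{a(\nu-a)}\beta\log r+C_N+\mathcal T_N .$$
Letting $u\to1$ and using (16) and (17),
$$C_N=\log\frac{Z_N^H(0)}{Z_N^H(a)}-2aN\log2=\frac{a(\nu-a)}\beta\,\ell+K^H+O(1/N).$$

### 6.5 Conclusion

In all three cases $\mathcal T_N=O(1/s)$ and $s\le N$. This proves Theorem 2.

For Theorem 1, fix $s\ge1$ and let $N\to\infty$, with the gap determined by $s$. The rescaled gap converges to the interval in the definition of $E(0;t)$, with $t$ related to $s$ as in Theorem 1. So $P_N\to E(0;t)$ for all but countably many $t$.

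The explicit terms of Theorem 2 converge to those of Theorem 1, and the error $O(1/N)$ in $C_N$ disappears. Lemma 7 gives the expansion $\mathcal E$, with $c_j=-f_j(0)/(\vartheta j)$. The exceptional values of $t$ are covered by the left continuity of $E(0;\cdot)$.

It remains to prove the symmetry. In the two cases concerned, $b=0$. Put
$$\hat X_m=\sqrt\tau X_m,\qquad \hat s=\sqrt\tau\,s,\qquad \hat\nu=\nu/\sqrt\tau=\tau^{1/2}-\tau^{-1/2}.$$
In these variables the recursion (15), and the polynomials inside the expectations in (18) and (20), depend on $\beta$ only through $\hat\nu$. At $\mu=0$ their coefficients lie in $\mathbb Q[\hat\nu]$. They are also invariant under $(\hat X,\hat s,\hat\nu)\mapsto(-\hat X,-\hat s,-\hat\nu)$. So the coefficient of $\hat s^{-j}$ lies in $\mathbb Q[\hat\nu]$ and has the parity of $j$. ∎

*Remark.* One further step of (15) gives
$$c_1=\frac{\nu(31\tau-54\nu^2)}{96\tau^2}\ \text{ for }TW_\beta,\qquad c_1=\frac{\nu(7\tau-10\nu^2)}{32\tau^2}\ \text{ for }\mathrm{Sine}_\beta .$$
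For $\beta=1$ the first value gives the term $-1/(24\sqrt2\,t^{3/2})$, in agreement with [BBD].

## 7. Proof of Theorem 3

Put $\eta=\beta k$. Let $P_{N+k}(k)$ be the probability that the ensemble with $N+k$ points has exactly $k$ points in the gap used to define $P_N$. For fixed $s$ outside a countable set, $P_{N+k}(k)/P_N\to E(k;t)/E(0;t)$ as $N\to\infty$.

By a diagonal argument and left continuity, it suffices to prove the stated asymptotics for $P_{N+k}(k)/P_N$ when $s\to\infty$ and $N\ge s^5$. All limits below are taken in this regime. Put
$$\Omega_k=\frac{\Gamma(1+\tau)^k}{k!\,(2\pi\tau)^k},\qquad\text{so that}\qquad (2\pi)^{k/2}\,\Omega_k\Upsilon_k=G_k .$$

### 7.1 Soft edge and bulk

**The effect of the charge.** Subtract (18) or (20) at $\eta=0$ from the same equation at $\eta$. Evaluate the expectations by (19), or by (14) and (21), and integrate from $\mu=1$ using Lemma 7. As $\mu\to1$, the ratio $P_N^\eta/P_N$ tends to $1$ in case (S) and to $2^{\eta N}$ in case (B). Hence, up to a factor $e^{O(1/s)}$,
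$$\frac{P_N^\eta}{P_N}=\begin{cases}\Big(\dfrac{(1+\mu)e^{1-\mu}}2\Big)^{\eta N}\Big(\dfrac{1+\mu}{2\mu}\Big)^{\eta(\eta+\nu)/\beta}&\text{(S)},\\[3mm]
(1+\mu)^{\eta N}\,\mu^{-\eta^2/(2\beta)}\Big(\dfrac{1+\mu}2\Big)^{\eta(\eta+\nu)/\beta}&\text{(B)}.\end{cases} \tag{23}$$

**An exact formula.** Parametrize the $k$ points in the gap by $\xi_1,\dots,\xi_k$ as follows.

* In case (S) they are $2N(1+g)+\iota\xi_i$, with $\iota=2Ngr/\sqrt s$. Put
$$\Theta=(2Ne^{-1-g})^{\eta N},\qquad \Psi(\xi)=e^{-Ngr\xi/\sqrt s}\prod_j(1+\epsilon_j),\qquad \epsilon_j=\frac{g(r+gx_j)\xi}{\sqrt s}.$$
* In case (B) they are $\alpha+\iota\xi_i$, with $\iota=2\mu/\sqrt s$. Put
$$\Theta=1,\qquad \Psi(\xi)=\cos^N(\iota\xi/2)\prod_j(1+\epsilon_j),\qquad \epsilon_j=\frac{x_j\tan(\iota\xi/2)}\varepsilon .$$

Factor out the value at $\xi=0$ of the weight of these points and of their interaction with the other $N$ points. This gives
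$$\frac{P_{N+k}(k)}{P_N}=\binom{N+k}k\frac{Z_N}{Z_{N+k}}\ \Theta\ \frac{P_N^\eta}{P_N}\ \iota^{n_k}\int_{\mathbb R^k}\Phi(\xi)\,d\xi. \tag{24}$$
Here $\Phi(\xi)=|\Delta(\xi)|^\beta\,\mathbb E\prod_i\Psi(\xi_i)^\beta$ when all $k$ points lie in the gap, and $\Phi=0$ otherwise. The expectation is taken with charge $\eta$. In case (B), each factor $|\xi_i-\xi_l|$ is replaced by $\iota^{-1}|e^{i\iota\xi_i}-e^{i\iota\xi_l}|$.

**The limit of the integral.** Fix $\xi\in\mathbb R$. Then $\max_j|\epsilon_j|\to0$. By Proposition 5, $\sum_j\epsilon_j^2\to\xi^2$ in probability. Replacing each $\log(1+\epsilon_j)$ by $\epsilon_j$ in $\log\Psi(\xi)$ gives a quantity that is $O(|X_1|/\sqrt s)+o(1)$. Therefore
$$\Psi(\xi)\to e^{-\xi^2/2}\ \text{ in probability},\qquad 0\le\Psi(\xi)\le e^{C_\xi|X_1|}.$$
The bound $\|X_1\|_{L^q}\le C\sqrt q$ gives uniform integrability. So $\Phi(\xi)\to|\Delta(\xi)|^\beta e^{-\tau|\xi|^2}$ pointwise on $\mathbb R^k$.

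The joint density of the $N+k$ ordered points is log-concave. The set of ordered configurations with exactly $k$ points in the gap is convex. By Prékopa's theorem, marginals of log-concave functions are log-concave, so $\Phi$ is log-concave on the chamber $\mathcal C=\{\xi_1<\dots<\xi_k\}$. Hence $\log\Phi$ converges uniformly on compact subsets of $\mathcal C$.

Fix $\xi^0\in\mathcal C$ and a large number $R_0$. The set
$$\{(\xi^0+\xi)/2:\ \xi\in\overline{\mathcal C},\ |\xi-\xi^0|\le2R_0\}$$
is a compact subset of $\mathcal C$. Eventually $\log\Phi$ is uniformly bounded on it, and is at most $\log\Phi(\xi^0)-1$ at its points at distance $R_0$ from $\xi^0$. Concavity along rays from $\xi^0$ then gives $\Phi(\xi)\le Ce^{-|\xi|/R_0}$ on $\mathcal C$. By symmetry, dominated convergence and Mehta's integral,
$$\int\Phi\ \longrightarrow\ \beta^{-n_k/2}(2\pi)^{k/2}\,\Upsilon_k. \tag{25}$$

**Collecting the factors.** We use (16), Stirling's formula and (23).

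In case (S) we have $\iota\sim2\sqrt{N\mu}$ and $N(1-g-\mu+\log(1+\mu))=s/3+o(1)$. Also
$$\binom{N+k}k\frac{Z_N}{Z_{N+k}}\sim\Omega_k\,\tau^{n_k}(\tau N)^{-\tau k^2}(e/N)^{\eta N}.$$
So (24) and (25) give
$$\frac{P_{N+k}(k)}{P_N}\sim G_k\,e^{\beta ks/3}\,(\beta N\mu)^{n_k/2}(\tau N)^{-\tau k^2}(2\mu)^{-k(\beta k+\nu)}=G_k\frac{e^{\beta ks/3}}{(4\beta s)^{k(\tau k+\nu)/2}} .$$

In case (B) we have $N\log(1+\mu)=s+o(1)$ and $\binom{N+k}kZ_N/Z_{N+k}\sim\Omega_k(\tau N)^{-\nu k}$. So
$$\frac{P_{N+k}(k)}{P_N}\sim G_k\,e^{\beta ks}\,(\tau N)^{-\nu k}\mu^{-\tau k^2}2^{-k(\beta k+\nu)}\Big(\frac{4\mu^2}{\beta s}\Big)^{n_k/2}=G_k\frac{e^{\beta ks}}{(4\beta s)^{k(\tau k+\nu)/2}} .$$

### 7.2 Hard edge

Write the $k$ points as $u\xi_i/N$ with $0<\xi_i<Nu$. Put $m=n_k+ka$, and write $P_{N,a}$ to show the exponent. Then
$$P_{N+k}(k)=\binom{N+k}k\frac{Z_N^H(a+\eta)}{Z_{N+k}^H(a)}\,P_{N,a+\eta}\,\Big(\frac uN\Big)^m\int_{(0,Nu)^k}|\Delta(\xi)|^\beta\,\mathbb E\prod_i\xi_i^a\,\Psi(\xi_i)^\beta\,d\xi,$$
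where $\Psi(\xi)=\prod_j\big(1-u\xi/(N\lambda_j)\big)$ and the expectation is taken with exponent $a+\eta$.

By (22) and Proposition 5, $\Psi(\xi)\to e^{-\xi}$ in probability, and $0\le\Psi(\xi)\le e^{-\xi+|X_1|/2}$ on $(0,Nu)$. By dominated convergence and the Laguerre integral, the integral above tends to $\beta^{-m}\Upsilon_k\Pi_k(a)$.

From (16),
$$\binom{N+k}k\frac{Z_N^H(a+\eta)}{Z_{N+k}^H(a)}\sim\frac{(2\pi)^k\,\Omega_k\,(\tau N)^{2m}}{\Pi_{2k}(a)} .$$
From Theorem 2 and Lerch's formula,
$$\frac{P_{N,a+\eta}}{P_{N,a}}\sim(2\pi)^{-k}\,\Pi_{2k}(a)\,2^{k(2a+\beta k-3\nu)}\,(\tau s)^{k(\nu-2a-\beta k)}\,e^{\beta ks/2}.$$
Multiplying, and using $Nu\sim s/4$, gives
$$\frac{P_{N+k}(k)}{P_{N,a}}\sim\Omega_k\Upsilon_k\,\Pi_k(a)\,(\beta s)^{-k(a+\tau k)}\,e^{\beta ks/2}.$$
Since $\Omega_k\Upsilon_k=(2\pi)^{-k/2}G_k$, this is the claim. ∎
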